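# Subcubic Convex Optimization with Nearly Optimal Oracle Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a randomized method that minimizes a convex function of $d$ variables to high accuracy with $\widetilde O(d)$ subgradient evaluations and $\widetilde O(d^{8/3+o(1)})$ further arithmetic operations. The number of evaluations is optimal up to logarithms. The arithmetic cost improves on the $\widetilde O(d^3)$ bound of the fastest cutting-plane methods. The method applies its preconditioner through random sketches and uses convexity to absorb the resulting noise. The exponent $8/3$ uses matrix multiplication bounds from 2026; those published in 2024 give $2.686$.

## 1 Introduction

We study the convex minimization problem

$$\min_{w\in\mathbb R^d} f(w). \tag{1}$$

A central example is the finite sum $f=\frac1n\sum_{i=1}^n f_i$ of empirical risk minimization, where one gradient costs one pass over the data. A first-order oracle returns $f(u)$ and a subgradient at a query point $u$. A point $w$ is $\epsilon$-suboptimal if $f(w)\le\min f+\epsilon$.

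**Definition 1.** *A convex function $f:\mathbb R^d\to\mathbb R$ is $(G,R)$-regular if it has a minimizer $w^*$ with $\|w^*\|\le R$ and is $G$-Lipschitz on $\{\|w\|\le 2R\}$.*

An $L$-smooth, $\lambda$-strongly convex function is regular with $R=\|\nabla f(0)\|/\lambda$ and $G=3LR$. Our bounds are polylogarithmic in $GR/\epsilon$, and hence in the condition number $L/\lambda$. We count exact real operations, including comparisons, square roots and draws of standard Gaussians.

### 1.1 Stochastic Second-order Methods

In high dimension, first-order methods for finite sums must depend polynomially on the condition number (Woodworth and Srebro, 2016). Sub-sampled and sketched Newton methods try to reduce this dependence cheaply (Pilanci and Wainwright, 2017). Wang and Zhang (2017) combined variance reduction with a minibatch preconditioner that is never formed or inverted, and asked how to use noisy second-order information more efficiently. Their guarantees are local for non-quadratic losses, need small effective dimension, and remain polynomial in $L/\lambda$.

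### 1.2 Cutting-plane Methods

Cutting-plane methods learn a metric from past subgradients. They remove the polynomial dependence on conditioning for every convex function. Vaidya (1989) used $\widetilde O(d)$ oracle calls, which is optimal up to logarithms at high accuracy (Nemirovski and Yudin, 1983; Braun et al., 2017).

Lee, Sidford and Wong (2015) lowered the arithmetic cost to $\widetilde O(d^3)$. Jiang et al. (2020) reached $O(d^2)$ operations per call, the price of one product with a dense preconditioner. They conjectured that this is optimal for the feasibility problem, through which these methods solve (1).

We show that (1) can be solved faster. Our contributions are the following.

- We prove that, for function minimization, a cutting-plane method needs only noisy samples of its center in most iterations. The noise can have length about $\sqrt d$ in the local norm.
- We generate these samples in subquadratic amortized time. This gives $\widetilde O(d)$ oracle calls and $\widetilde O(d^{8/3+o(1)})$ operations.

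### 1.3 Notations

For $H\succ0$, let $\|x\|_H^2=x^\top Hx$, and let $\mathrm{dist}_H$ be the corresponding distance. The Euclidean projection onto a subspace $\mathcal V$ is $\Pi_{\mathcal V}$. The matrix multiplication exponent is $\omega$. The notation $\widetilde O$ hides powers of $\log(dGR/(\epsilon\delta))$, where $\delta$ is the failure probability.

### 1.4 Organization

Section 2 describes the method and Section 3 states the guarantees. Section 4 implements the noisy preconditioner, and Section 5 concludes. Proofs are in the appendices.

## 2 Minibatch Cutting-plane Iterations with Noisy Centers

Rescale so that $G=R=1$, and let $\epsilon,\delta\le1/2$. The basic routine receives a level $\tau\ge f(0)-1$. It either returns a point with $f(u)\le\tau+\epsilon$ or fails. Its speed depends on an exponent $\gamma$.

**Condition 1.** *The number $\gamma\in[0.3,1/3]$ satisfies $\omega\le3-2\gamma$, and a $d\times d$ matrix can be multiplied by a $d\times\lceil d^\gamma\rceil$ matrix in $d^{2+o(1)}$ operations.*

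This holds with $\gamma=1/3$ (Lemma 15). Set

$$\beta=\frac{c}{\log(d/(\epsilon\delta))},\quad k=\lceil1/\beta\rceil,\quad \sigma=\beta^2,\quad \alpha=d^{-1/2},$$

$$b=\lceil d^\gamma\rceil,\quad B=\lceil d/(b\beta^3)\rceil,\quad T=bB,\quad \epsilon'=\epsilon/(4b).$$

Taking the absolute constant $c$ small makes $\beta\log(T/(\epsilon\delta))$ smaller than any constant needed below.

### 2.1 Algorithm Description

**A quadratic model.** Cut $j$ is an affine function $s_j$, with gradient $-a_j$, that is nonnegative on $\{f\le\tau\}$. It has weights $\kappa_j,\mu_j$, both initially $1$. Define

$$Q(w)=\|w\|^2+\sum_j\big(\kappa_js_j(w)^2-2\mu_js_j(w)\big),\qquad H=I+\sum_j\kappa_ja_ja_j^\top .$$

The *center* is $z=\arg\min Q$, so $Q(w)=Q(z)+\|w-z\|_H^2$. To *relax* term $j$ at a point $x$ is to set

$$(\kappa_j,\mu_j)\leftarrow\big(\kappa_j/2,\ \mu_j-\kappa_js_j(x)/2\big).$$

**Phases.** Each iteration makes either a cut or a *move*. Let $\Gamma=\sum_j1/\kappa_j$, and let the *clock* $N$ be $\Gamma$ plus the number of moves. An iteration that starts at clock $N$ belongs to phase $\lfloor N/B\rfloor$.

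A vector is *listed* if, in the current phase, it was returned by the oracle or was the normal $a_j$ of a term selected for relaxation. Let $\mathcal N$ be the subspace orthogonal to all listed vectors. The *noise* $\zeta$ is a standard Gaussian in the Euclidean space $(\mathcal N,\|\cdot\|_H)$.

**Access to the center.** Section 4 implements three operations.

- *Estimate* implicitly fixes a point $\hat z$ with $\|\hat z-z\|_H\le\beta/10$. For each listed $a$, it provides $a^\top\hat z$ and a number $\nu(a)\in[0.9,1.1]\cdot\|a\|_{H^{-1}}$.
- *Sample* returns $\hat z+\sigma\zeta$ with fresh noise.
- *Reveal* returns $\hat z$ itself. It is expensive and is used only in moves.

**Anchors.** An *anchor* $(y,\ell)$ records that $f$ is typically at most about $\tau+\ell$ at noisy copies of $y$. We keep a working anchor and a stack of older ones. In phase $p$, an entry pushed at the end of phase $q$ has *height* $h$ if the highest binary digit in which $p$ and $q$ differ is that of $2^h$.

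**Algorithm 1** Minibatch cutting-plane iterations at level $\tau$.

Start with no cuts, $(y,\ell)=(0,2)$ and an empty stack. Repeat the following while $N<2T$, and fail if the loop ends.

1. **Query.** If the stack is empty, put $(\bar y,\bar\ell)=(y,\ell)$. Otherwise let the top entry $(y^+,\ell^+)$ have height $h$, and put
$$\theta=(2^{h+1}kB)^{-1/2},\qquad(\bar y,\bar\ell)=(1-\theta)(y,\ell)+\theta(y^+,\ell^+).$$
Take an estimate $\hat z$ and $k$ samples. Obtain values and subgradients $g_i$ at
$$u_i=(1-\alpha)\bar y+\alpha(\hat z+\sigma\zeta_i),\qquad i=1,\dots,k.$$
If some $f(u_i)\le\tau+\epsilon$, return $u_i$. Otherwise, if some $g_i=0$, fail.

2. **Test.** List the $g_i$ and take a new estimate $\hat z'$. Accept $i$ if
$$f(u_i)+g_i^\top(\hat z'-u_i)\ge\tau-\beta\nu(g_i).$$

3. **Cut**, if some $i$ is accepted. For one such $i$, insert
$$s(w)=\beta^2-\beta\, g_i^\top(w-\hat z')/\nu(g_i).$$
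Take an estimate and one sample $\tilde z$ for the new model. List the normals of the terms in $J=\{j:\kappa_j|s_j(\tilde z)|\ge10\beta\}$. Take an estimate $\hat z''$ and relax these terms at $\hat z''$.

4. **Move**, if no $i$ is accepted. Reveal $\hat z$ and set $y\leftarrow(1-\alpha)\bar y+\alpha\hat z$ and $\ell\leftarrow(1-\alpha)\bar\ell$. If the stack is nonempty and $\ell\le\ell^++\epsilon'$, pop it and set $\ell\leftarrow\ell^+$.

5. **New phase**, if $\lfloor N/B\rfloor$ has changed. Push $(y,\ell)$. Among entries of equal height in the new phase, keep only the oldest. Reset $(y,\ell)=(0,2)$.

### 2.2 Connection to Existing Methods

The relaxation is a form of iteratively reweighted least squares. Counting retained cuts by a determinant follows an idea of Atkinson and Vaidya (1995). The alternative between a cut and a descent step resembles linear coupling (Allen-Zhu and Orecchia, 2017).

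Gaussian perturbation of queries is standard in parallel optimization (Duchi et al., 2012; Bubeck et al., 2019). Noisy matrix–vector products speed up interior-point methods for explicit problems (Cohen et al., 2019; Lee, Song and Zhang, 2019). Representing an inverse matrix by Gaussian samples recalls the ensemble Kalman filter (Evensen, 1994).

## 3 Convergence Analysis

Call an event *negligible* if its probability is $e^{-\Omega(1/\beta)}$. We exclude $O(T^2)$ such events per run, including failures of the three operations. Each statement is proved assuming that none has occurred earlier.

### 3.1 Number of Cuts

Let $r_j=\mu_j-\kappa_js_j(z)$. These numbers act as dual multipliers.

**Lemma 2.** *Each $s_j$ is nonnegative on $\{f\le\tau\}$ and has $\|a_j\|_{H^{-1}}\ge\beta/2$ just before its insertion. Moreover:*

1. *At all times $\mu_j,r_j\in[1/2,3/2]$.*
2. *An insertion changes $\min Q$ by an amount in $[-6\beta^2,0]$.*
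3. *A relaxation step that raises $\Gamma$ by $\Delta$ changes $\min Q$ by an amount in $[32\beta^2\Delta-\beta^2,\ 113\beta^2\Delta]$.*

Relaxations raise $\min Q$, and a feasible point bounds it from above. So most cuts are never relaxed, and a determinant argument applies to them.

**Lemma 3.** *If $f(w^*)\le\tau-\epsilon$, then $\Gamma\le5T/4$ at all times.*

The center also moves slowly, which is what makes sketching affordable.

**Lemma 4.** *Suppose that during some interval the center goes from $z^0$ to $z$ and $\Gamma$ grows by $\Delta$. Let $\bar H$ be $H$ without the terms inserted or relaxed in that interval. Then $\|z-z^0\|_{\bar H}^2\le5\Delta$.*

### 3.2 Number of Moves

The next lemma lets us reuse an anchor with fresh noise. The error depends on the number of new noise directions, and not on $d$.

**Lemma 5.** *Let $\zeta_0$ and $\zeta$ be standard Gaussians in $(\mathcal N_0,\|\cdot\|_{H_0})$ and $(\mathcal N,\|\cdot\|_H)$. Suppose the two norms agree on a subspace $\mathcal N^\circ\subseteq\mathcal N_0\cap\mathcal N$ of codimension at most $D$ in $\mathcal N$. If $\mathcal K$ is closed and convex, $\rho>0$, and $\Pr[y+\rho\zeta_0\in\mathcal K]\ge3/4$, then*

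$$\Pr\big[\mathrm{dist}_H(y+\rho\zeta,\mathcal K)\le\rho(4+10\sqrt D)\big]\ge0.98 .$$

A rejected subgradient shows enough descent to pay for this error. Consequently there are few moves.

**Lemma 6.** *Algorithm 1 makes $O\big((\sqrt d+b\sqrt{kB})\log(b/\epsilon)\big)$ moves. This number is at most $T/2$, and is $\widetilde O(d^{(1+\gamma)/2})$.*

### 3.3 Improved Runtime Guarantee

**Theorem 7.** *Let $f$ be $(G,R)$-regular, $\epsilon\le GR/2$ and $\delta\le1/2$, and assume Condition 1. With probability at least $1-\delta$, bisection over $\tau$ with Algorithm 1 finds an $\epsilon$-suboptimal point using*

$$O\Big(d\log^5\frac{dGR}{\epsilon\delta}\Big)\ \text{oracle calls}\quad\text{and}\quad\widetilde O\big(d^{3-\gamma+o(1)}\big)\ \text{operations}.$$

*In particular, $\widetilde O(d^{8/3+o(1)})$ operations suffice.*

Table 1: High-accuracy methods for (1), ignoring logarithms and $o(1)$ terms in exponents.

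| Method | Oracle calls | Operations |
|---|---|---|
| Ellipsoid | $d^2$ | $d^4$ |
| Vaidya (1989) | $d$ | $d^{\omega+1}$ |
| Lee, Sidford and Wong (2015); Jiang et al. (2020) | $d$ | $d^3$ |
| Theorem 7 | $d$ | $d^{8/3}$ |

For linear predictors, the amortized cost of an iteration is less than one product with a dense data matrix.

**Corollary 8.** *Let $f(w)=F(Xw)$ be regular, where $X\in\mathbb R^{n\times d}$, $n\ge d$, and $F$ is convex. Then $\widetilde O(d)$ calls to a first-order oracle for $F$ and $\widetilde O(nd^{5/3+o(1)})$ operations suffice.*

**Corollary 9.** *An integer-valued submodular function on $d$ elements, bounded in absolute value by $U$, can be minimized with probability $1-\delta$ using $d^2\log^{O(1)}(dU/\delta)$ evaluations and $d^{8/3+o(1)}\log^{O(1)}(dU/\delta)$ operations.*

**Remark 1.** Standard cutting-plane methods spend $\widetilde O(nd^2)$ operations in the setting of Corollary 8. The loss $F$ need not be separable. For explicit losses such as the hinge loss, interior-point methods are faster. Corollary 9 lowers the $d^3$ term in the weakly polynomial bound of Lee, Sidford and Wong (2015).

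**Remark 2.** Lemma 6 uses the sublevel sets of a convex function. Theorem 7 therefore leaves open the conjecture of Jiang et al. (2020) for feasibility with only a separation oracle.

## 4 Analysis of the Sketched Preconditioner

At the start of a phase we compute the center $z_0$ and a matrix $C$ with $C^\top HC=I$. We then use coordinates $w=z_0+Cx$ and write $\bar a=C^\top a$. Only terms with listed normals change during the phase, so

$$Q(z_0+Cx)=\|x\|^2+\psi(x),$$

where $\psi$ is an explicit quadratic in the numbers $\bar a^\top x$ with $a$ listed. Let $\mathcal V$ be the span of these $\bar a$. The center's coordinate vector $x^\circ$ lies in $\mathcal V$. The noise is $C\xi$, with $\xi$ a standard Gaussian in $\mathcal V^\perp$.

We divide each phase into *stages*. A stage ends with any iteration that makes a move or changes $\lfloor N/b\rfloor$ or $\lfloor N/B\rfloor$.

Computing $\bar a$ separately for each subgradient is too expensive. A new subgradient is therefore *pending* until the end of its stage, when all pending vectors are multiplied together and become *settled*. Normals that predate the phase are precomputed, and are settled as soon as they are listed.

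Let $\mathcal S$ be the span of the settled $\bar a$, with orthonormal basis matrix $E$. Let $\mathcal P=\mathcal V\cap\mathcal S^\perp$. It is spanned by the vectors $p_a=\Pi_{\mathcal S^\perp}\bar a$ with $a$ pending. We never form $p_a$, and use instead

$$p_a^\top x=a^\top(Cx)-(\Pi_{\mathcal S}\bar a)^\top x. \tag{2}$$

Once $J$ is chosen in step 3, we know whether the iteration ends the stage. If it does, we take $\hat z''=z$ exactly. We compute it from scratch if the phase also ends. Otherwise we first settle all pending vectors, which makes (3) below exact. Apart from this last set $J$, a stage lists at most $K=2kb$ vectors.

**Estimate.** Put $\eta=\beta/(60\sqrt b)$ and $M=\lceil100K/\eta^2\rceil$. Each stage uses a fresh $d\times M$ matrix $\Phi$ with independent $N(0,1/M)$ entries. We solve

$$\min_{v,v'}\ \|v\|^2+\|v'\|^2+\psi(Ev+\Pi_{\mathcal P}\Phi v'). \tag{3}$$

Its coefficients require only $E^\top\bar a$ and $\Phi^\top p_a$. The solution implicitly defines $\hat x=Ev+\Pi_{\mathcal P}\Phi v'$ and $\hat z=z_0+C\hat x$.

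**Lemma 10.** *Problem (3) implements Estimate, and $\|\Pi_{\mathcal P}\hat x\|\le4\sqrt b$.*

**Sample.** Take a fresh standard Gaussian $d\times m$ matrix $\Psi$, where $m=\lceil16K+64b/\sigma^2\rceil$. Find the minimum-norm solution of

$$p_a^\top\Psi v''=p_a^\top\Phi v'\quad\text{for all pending }a. \tag{4}$$

Add a solution of the homogeneous system, chosen using only the data in (4), so that $\|v''\|=\sigma$. Return $z_0+C\tilde x$, where $\tilde x=Ev+\Pi_{\mathcal S^\perp}\Psi v''$.

**Lemma 11.** *This construction implements Sample, and $\Pi_{\mathcal V}\tilde x=\hat x$.*

To implement *Reveal*, we settle the vectors that were listed when the sample was drawn, and project $\tilde x$ onto their span.

**Theorem 12.** *With this implementation, Algorithm 1 uses $\widetilde O(d^{3-\gamma+o(1)})$ operations.*

## 5 Conclusion

Noisy second-order information suffices to minimize any regular convex function with nearly optimal oracle complexity and subquadratic amortized work per gradient. The result is asymptotic and relies on fast matrix multiplication. We have not analyzed bit complexity, and we do not know whether $8/3$ is optimal.

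# Appendix

## A Proofs for Section 3

### A.1 Proof of Lemma 2

Let $g=g_i$ be accepted. If $f(w)\le\tau$, convexity and the test give $g^\top(w-\hat z')\le\beta\nu(g)$, so $s(w)\ge0$. The normal $a=\beta g/\nu(g)$ satisfies $\beta/2\le\|a\|_{H^{-1}}\le1.2\beta$. Hence $0\le s(z)\le2\beta^2$.

Insertion changes $\min Q$ by

$$\frac{(1-s(z))^2}{1+\|a\|_{H^{-1}}^2}-1\in[-6\beta^2,0].$$

It shifts the center by $-(1-s(z))(H+aa^\top)^{-1}a$, which has length at most $2\beta$ in the new norm.

Call $\kappa_j|s_j(z)|$ the *load* of term $j$. We show by induction that loads are at most $12\beta$ between iterations. We use

$$\kappa_j|a_j^\top x|\le\|x\|_H\quad\text{for all }x. \tag{5}$$

By (5), loads are at most $14\beta$ after an insertion. Also, $\kappa_ja_j^\top\zeta$ is a centered Gaussian of variance at most $1$. Outside a negligible event, therefore, $\kappa_j|s_j(\tilde z)-s_j(z)|\le\beta$. So terms outside $J$ have load at most $11\beta$, and terms in $J$ have $\kappa_j|s_j(\hat z'')|\in[8\beta,15\beta]$.

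The relaxed model is

$$Q_+(w)=Q(w)-\sum_{j\in J}\frac{\kappa_j}2\big(s_j(w)-s_j(\hat z'')\big)^2+\sum_{j\in J}\frac{\kappa_j}2s_j(\hat z'')^2 .$$

It has the same gradient as $Q$ at $\hat z''$, and $H/2\preceq H_+\preceq H$. With $e=\|\hat z''-z\|_H\le\beta/10$, its center therefore satisfies $e^2\le\|\hat z''-z_+\|_{H_+}^2\le2e^2$. Thus $\|z_+-z\|_{H_+}\le0.3\beta$, which restores the bound on the loads. Furthermore,

$$\min Q_+-\min Q=\sum_{j\in J}\frac{(\kappa_js_j(\hat z''))^2}{2\kappa_j}+e^2-\|\hat z''-z_+\|^2_{H_+}.$$

Since $\Delta=\sum_{j\in J}1/\kappa_j$, this proves part 3.

Every iteration starts with $\Gamma<2T$, so $\Gamma\le4T$ throughout. Each term is relaxed at most $\log_2(4T)$ times, which gives $|\mu_j-1|\le8\beta\log_2(4T)\le1/4$. Loads are at most $14\beta\le1/4$, and part 1 follows. □

### A.2 Proof of Lemma 3

Each term of $Q$ can be written as

$$\kappa_js_j^2-2\mu_js_j=-2r_js_j-\kappa_js_j(z)^2+\kappa_j\big(s_j-s_j(z)\big)^2. \tag{6}$$

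Dropping the last summand from every term leaves a convex function with the same value and gradient as $Q$ at $z$. It is minimized at $z$, so

$$\min Q\le\|w^*\|^2-2\sum_jr_js_j(w^*).$$

The ball of radius $\epsilon$ around $w^*$ lies in $\{f\le\tau\}$. Hence $s_j(w^*)\ge\epsilon\|a_j\|$. After $t$ cuts, Lemma 2 now gives

$$-7\beta^2t+32\beta^2(\Gamma-t)\le\min Q\le1-\epsilon\sum_j\|a_j\|.$$

For $t\le T$, this implies $\Gamma-t\le T/4$ and $\sum_j\|a_j\|\le(1+T)/\epsilon$.

It remains to rule out $t=T$. In that case at least $3T/4$ terms have never been relaxed. Add their matrices $a_ja_j^\top$ to $I$ in order of insertion. Just before $a_j$ is added, the partial sum is dominated by the matrix $H$ that preceded its insertion. So each addition multiplies the determinant by at least $1+\beta^2/4$. Therefore

$$\frac d{8\beta}\le\frac{3T}4\log\Big(1+\frac{\beta^2}4\Big)\le d\log\Big(1+\frac{(1+T)^2}{\epsilon^2}\Big),$$

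which contradicts the choice of $\beta$. □

### A.3 Proof of Lemma 4

A superscript $0$ refers to the start of the interval. Let $\mathcal J$ contain the terms inserted or relaxed during it, with $r_j^0=\kappa_j^0=0$ for inserted terms. Let $\bar Q$ be $Q$ without the terms in $\mathcal J$. By (6),

$$\bar Q(w)-\sum_{j\in\mathcal J}\big(2r_j^0s_j(w)+\kappa_j^0s_j(z^0)^2\big)=Q^0(z^0)+\|w-z^0\|_{\bar H}^2,$$

because both sides have the same value, gradient and Hessian at $z^0$. Taking $w=z$ gives

$$\|z-z^0\|_{\bar H}^2\le Q(z)-Q^0(z^0)+\sum_{j\in\mathcal J}\big(2(\mu_j-r_j^0)s_j(z)-\kappa_js_j(z)^2\big).$$

Each summand is at most $(\mu_j-r_j^0)^2/\kappa_j\le9/(4\kappa_j)$. Each $j\in\mathcal J$ contributed at least $1/(2\kappa_j)$ to $\Delta$. By Lemma 2, the right side is at most $113\beta^2\Delta+9\Delta/2\le5\Delta$. □

### A.4 Proof of Lemma 5

Write $\zeta_0=\zeta^\circ+\zeta_0'$, where $\zeta^\circ$ is standard Gaussian in $\mathcal N^\circ$ and $\zeta_0'$ is independent and symmetric. Each of the two points $y+\rho(\zeta^\circ\pm\zeta_0')$ lies in $\mathcal K$ with probability at least $3/4$. So their midpoint $y+\rho\zeta^\circ$ lies in $\mathcal K$ with probability at least $1/2$.

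By Lemma 13, applied within $\mathcal N^\circ$, we have $\mathrm{dist}_H(y+\rho\zeta^\circ,\mathcal K)\le4\rho$ except with probability $e^{-8}$.

We can also write $\zeta=\zeta^\circ+\zeta'$, with the same law for $\zeta^\circ$ and with $\mathbb E\|\zeta'\|_H^2\le D$. By Markov's inequality, $\|\zeta'\|_H\le10\sqrt D$ except with probability $0.01$. □

### A.5 Proof of Lemma 6

Put $\rho=\alpha\sigma$. Let $\bar\tau$ be $\tau$ plus $\epsilon'$ times the number of pops so far. There are at most $2b$ pops, so $\bar\tau\le\tau+\epsilon/2$.

Call $(y,\ell)$ *certified in phase $q$* if, for the noise distribution at some moment of that phase,

$$\Pr[f(y+\rho\zeta)\le\bar\tau+\ell]\ge3/4.$$

**Anchors are certified.** We show by induction that the working anchor is certified in the current phase. Then each stack entry is certified in the phase that pushed it.

The anchor $(0,2)$ is certified. Indeed, with probability at least $3/4$ we have $\|\rho\zeta\|\le\rho\|\zeta\|_H\le2\sigma\le1$, and then $f(\rho\zeta)\le f(0)+1\le\tau+2$. A pop preserves certificates, because it lowers $\ell$ by at most $\epsilon'$ and raises $\bar\tau$ by $\epsilon'$.

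To treat moves, consider a query $u$ with noise $\zeta$ in phase $p$. Within a phase $\mathcal N$ only shrinks, and $H$ is unchanged on it. So Lemma 5 applies to the working anchor with $D=0$.

Suppose the top entry was pushed in phase $q$. Let $\mathcal N^\circ$ be orthogonal to all vectors listed since the start of that phase. The norm has not changed on $\mathcal N^\circ$. At most $k$ vectors are listed per unit of the clock, so Lemma 5 applies with

$$D\le k(p-q+1)B\le2^{h+1}kB=\theta^{-2}.$$

Thus, with probability at least $0.95$, the query is *typical*, meaning that

$$\mathrm{dist}_H(y+\rho\zeta,\{f\le\bar\tau+\ell\})\le4\rho,$$
$$\mathrm{dist}_H(y^++\rho\zeta,\{f\le\bar\tau+\ell^+\})\le14\rho/\theta,$$

and $\rho\|\zeta\|_H\le10\sigma$. If the stack is empty, take $\theta=0$ and omit everything involving $y^+$.

Let $\varphi(w)=f(u)+g^\top(w-u)\le f(w)$ be the returned linearization, and write $\|g\|_*=\|g\|_{H^{-1}}$. If the query is typical and rejected, then

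$$\begin{aligned}
\varphi(y+\rho\zeta)&\le\bar\tau+\ell+4\rho\|g\|_*,\\
\varphi(y^++\rho\zeta)&\le\bar\tau+\ell^++14\rho\|g\|_*/\theta,\\
\varphi(\hat z+\rho\zeta)&\le\varphi(\hat z')+(\beta/5+10\sigma)\|g\|_*\le\tau-(0.7\beta-10\sigma)\|g\|_*.
\end{aligned}$$

The point $u$ is the convex combination of these three points with weights $(1-\alpha)(1-\theta)$, $(1-\alpha)\theta$ and $\alpha$. Hence

$$f(u)=\varphi(u)\le\bar\tau+(1-\alpha)\bar\ell+\alpha(28\sigma-0.7\beta)\|g\|_*\le\bar\tau+(1-\alpha)\bar\ell. \tag{7}$$

Each query equals the proposed anchor point $(1-\alpha)\bar y+\alpha\hat z$ plus $\rho\zeta$. Suppose $\Pr[f(u)\le\bar\tau+(1-\alpha)\bar\ell]<3/4$. Then each of the $k$ independent queries, with probability at least $0.2$, is typical and violates (7). Such a query is accepted. So an uncertified move has probability at most $0.8^k$, which is negligible. Similarly, outside a negligible event, each minibatch contains a typical query.

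**Moves with an empty stack.** Follow the level of the bottom stack entry, or of the working anchor when the stack is empty. Pushes, pops and deletions leave this level unchanged. A move with an empty stack multiplies it by $1-\alpha$.

If such a move were to bring the level to $\epsilon/2$ or less, (7) would give a query with $f(u)\le\tau+\epsilon$. The algorithm would then already have returned. So there are at most $\lceil\sqrt d\log(4/\epsilon)\rceil$ such moves.

**Other moves.** An entry from phase $q$ has height $h$ in phase $p$ exactly when, for some integer $i\ge0$,

$$q\in[2i\cdot2^h,(2i+1)2^h),\qquad p\in[(2i+1)2^h,(2i+2)2^h).$$

Charge a move with this top entry to the pair $(h,i)$.

When $p$ enters the second interval, step 5 leaves at most one entry $(y^+,\ell^+)$ from the first. While $p$ remains there, all entries above it have smaller height. So the entry directly above it is the oldest of its height and is not deleted.

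Follow the level of that next entry, or of the working anchor when $(y^+,\ell^+)$ is on top. This level changes only through moves charged to $(h,i)$. Each such move replaces its excess over $\ell^+$ by at most $1-\theta$ times that excess. All levels lie in $[0,2]$, so the entry is popped within $\lceil\theta^{-1}\log(2/\epsilon')\rceil$ charged moves.

Since $p<2b$, at most $2b/2^h$ values of $i$ occur. The total is at most

$$\sum_{h\ge0}\frac{2b}{2^h}\Big\lceil\sqrt{2^{h+1}kB}\,\log\frac2{\epsilon'}\Big\rceil=O\big(b\sqrt{kB}\log(b/\epsilon)\big).$$

Finally, $B\ge\beta^{-3}$ gives $\sqrt d+b\sqrt{kB}\le3\beta T$. So the choice of $\beta$ makes the number of moves at most $T/2$. □

### A.6 Proof of Theorem 7

Suppose $f(w^*)\le\tau-\epsilon$. Then a query with a zero subgradient is returned, so step 1 cannot fail. Lemmas 3 and 6 give $N\le7T/4$ throughout, while every iteration raises $N$. Hence Algorithm 1 returns a point of value at most $\tau+\epsilon$.

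Start with $[\tau_-,\tau_+]=[f(0)-1,f(0)]$ and run the algorithm at the midpoint. Replace $\tau_+$ by the midpoint on success, and $\tau_-$ on failure. We always have $f(w^*)\ge\tau_--\epsilon$ and hold a point of value at most $\tau_++\epsilon$. After $\lceil\log_2(1/\epsilon)\rceil$ runs, that point is $3\epsilon$-suboptimal. Replace $\epsilon$ by $\epsilon/3$.

Each run makes at most $2Tk=O(d/\beta^4)$ oracle calls, and Theorem 12 bounds its other work. The excluded events have total probability $O(T^2\log(1/\epsilon))e^{-\Omega(1/\beta)}\le\delta$. □

### A.7 Proofs of Corollaries 8 and 9

For Corollary 8, modify the implementation in Appendix B.3. Keep $XCx$ with each stored vector $x$, and keep $Xz_0$ and the images under $X$ of all anchor points. This provides $Xu$ for every query $u$.

Represent a pending subgradient as $X^\top g$, where $g$ is a subgradient of $F$. It is used only in inner products with vectors whose images under $X$ are available, and each such product costs $O(n)$. When the stage ends, multiply all pending $g$ by $X^\top$ together. Splitting $X$ into $\lceil n/d\rceil$ blocks shows that each cost in Appendix B.3 grows by a factor $O(n/d)$.

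For Corollary 9, shift the function so that the empty set has value zero. Its Lovász extension $\phi$ is convex and $G_0$-Lipschitz on $\mathbb R^d$, with $G_0=2U\sqrt d$. Its value and a subgradient need $d$ evaluations and a sort. On $[0,1]^d$, the value $\phi(x)$ is an average of the function over the threshold sets of $x$ (Lovász, 1983).

Apply Theorem 7 with accuracy $1/2$ to $\phi(w)+G_0\,\mathrm{dist}(w,[0,1]^d)$. Projection onto the cube does not increase this objective. By integrality, the best threshold set of the projected output is a minimizer. □

## B Proofs for Section 4

### B.1 Proof of Lemma 10

Apply Lemma 4 from the start of the stage. At every estimate, $\Delta\le b$. The matrix $C^\top\bar HC$ is positive definite and differs from $I$ only by terms with settled normals. So it is block diagonal, and equals the identity on $\mathcal S^\perp$. Hence

$$\widetilde H:=C^\top HC\succeq C^\top\bar HC\succeq\Pi_{\mathcal S^\perp}. \tag{8}$$

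At the start of the stage, the center's coordinate vector lay in $\mathcal S$. Therefore $\|\Pi_{\mathcal P}x^\circ\|\le\sqrt{5b}\le3\sqrt b$.

Next we control the sketch. As $\mathcal V$ grows during the stage, it gains orthonormal directions $e_1,e_2,\dots$, at most $K$ of them while the sketch is in use. Their span always contains $\mathcal P$.

The algorithm's decisions and queries depend on $\Phi$ only through $\Pi_{\mathcal P}\Phi$. Thus $e_i$ is determined by $\Phi^\top e_1,\dots,\Phi^\top e_{i-1}$ and by randomness independent of $\Phi$. By rotational invariance, the vectors $\Phi^\top e_i$ are independent $N(0,I/M)$.

Pad these vectors to $K$ rows and apply Lemma 14. Outside a negligible event, all singular values lie in $[1-\eta/5,1+\eta/5]$. So, throughout the stage, the operator $W=\Pi_{\mathcal P}\Phi\Phi^\top\Pi_{\mathcal P}$ on $\mathcal P$ satisfies $\|W^{-1}-I\|\le\eta$.

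In (3), minimize over $v'$ with $\Pi_{\mathcal P}\Phi v'$ fixed. This leaves the function

$$\|x\|^2+\psi(x)+x^\top\mathcal Ex\quad\text{on }\mathcal V,\qquad\mathcal E=\Pi_{\mathcal P}(W^{-1}-I)\Pi_{\mathcal P}.$$

By (8), $-\eta\widetilde H\preceq\mathcal E\preceq\eta\widetilde H$. So (3) is strictly convex, and $(\widetilde H+\mathcal E)(\hat x-x^\circ)=-\mathcal Ex^\circ$. Taking the inner product with $\hat x-x^\circ$ and using (8) gives

$$\|\hat z-z\|_H=\|\hat x-x^\circ\|_{\widetilde H}\le\frac\eta{1-\eta}\|\Pi_{\mathcal P}x^\circ\|\le\frac\beta{10}.$$

This also gives $\|\Pi_{\mathcal P}\hat x\|\le4\sqrt b$.

For a listed $a$, let $q_a=(E^\top\bar a,\Phi^\top p_a)$, with $p_a=0$ if $a$ is settled. Then $a^\top\hat z=a^\top z_0+q_a^\top(v,v')$. Let $Z$ be the matrix of the quadratic part of (3). The same elimination gives

$$q_a^\top Z^{-1}q_a=\bar a^\top(\widetilde H+\mathcal E)^{-1}\bar a.$$

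Its square root is the required $\nu(a)$. □

### B.2 Proof of Lemma 11

System (4) says that $\Pi_{\mathcal P}\Psi v''=\Pi_{\mathcal P}\hat x$. By Lemma 14, outside a negligible event, the map $\Pi_{\mathcal P}\Psi:\mathbb R^m\to\mathcal P$ has least singular value at least $\sqrt m/2$. The minimum-norm solution then has norm at most $8\sqrt{b/m}\le\sigma$. Since $m>K$, the kernel is nontrivial, so the norm can be raised to exactly $\sigma$.

Now $\tilde x=\hat x+\Pi_{\mathcal V^\perp}\Psi v''$. The vector $v''$ depends on $\Psi$ only through $\Pi_{\mathcal P}\Psi$, which is independent of $\Pi_{\mathcal V^\perp}\Psi$. Conditionally on $\Pi_{\mathcal P}\Psi$ and the past, the second summand therefore has law $N(0,\sigma^2\Pi_{\mathcal V^\perp})$. □

### B.3 Proof of Theorem 12

We suppress polylogarithmic and $d^{o(1)}$ factors. There are then $d$ iterations and listings, and $b$ phases. By Lemma 6, there are $d/b+d^{(1+\gamma)/2}=O(d^{1-\gamma})$ stages. The numbers $K$ and $m$ are of order $b$. The number $M$ is of order $b^2=O(B)$, and $\dim\mathcal S=O(B)$.

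Let the rows of $A$ be the normals present at the start of the phase. Call $x$ *stored* if $x$, $Cx$ and $ACx$ are available. Storing a linear combination of $r$ stored vectors costs $dr$.

We keep the columns of $E$ stored, and keep $E^\top\bar a$ for each listed $a$. For pending $a$ we also keep $\Pi_{\mathcal S}\bar a$ and $\Phi^\top p_a$.

1. **Phases.** Matrix multiplication and recursive block Cholesky factorization give $H$, $C$, $z_0$ and stored versions of all existing $\bar a_j$ in $d^\omega$ operations. The exact center for the last relaxation costs the same. The total is $bd^\omega$.

2. **Gaussian columns.** The samples use $db$ columns and the stages use $d^{1-\gamma}b^2=O(db)$. We draw and store columns $d$ at a time, at cost $d^\omega$, and discard unused ones when a phase ends. The total is $bd^\omega$.

3. **Listing a subgradient.** Computing $E^\top\bar a=(CE)^\top a$ and $\Pi_{\mathcal S}\bar a$ costs $dB$. By (2), $\Phi^\top p_a$ costs $dM$.

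4. **Settling a stored vector.** Gram–Schmidt costs $dB$ and produces at most one new column $e$. Computing all the numbers $\bar a^\top e$ costs $dB$. For each pending $a$, add $(\bar a^\top e)e$ to $\Pi_{\mathcal S}\bar a$ and subtract $(\bar a^\top e)\Phi^\top e$ from $\Phi^\top p_a$. These updates cost $dK+dM+KM=O(dB)$.

5. **Estimates.** Problem (3) has $O(B)$ variables and terms. Forming it, inverting $Z$ and evaluating the required quantities costs $B^\omega$.

6. **Samples.** Forming and solving (4) costs $dKm+K^2m=O(db^2)$. Storing $\tilde x$ costs $dB$. The values $s_j(\tilde z)$ for old terms come from $AC\tilde x$. The $O(B)$ newer terms are evaluated directly, at cost $dB$.

7. **Ends of stages.** Multiplying the at most $K$ pending vectors by $C^\top$, then $C$, then $A$ costs $d^2$ by Condition 1. They are then settled as in item 4. A reveal costs a further $dB$.

Anchor updates cost $d$ per iteration. The total is therefore

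$$bd^\omega+d^2B+dB^\omega+d^{3-\gamma}.$$

Condition 1 gives $\omega+\gamma\le3-\gamma$. For $\gamma\in[0.3,1/3]$, it also gives $\omega(1-\gamma)\le(3-2\gamma)(1-\gamma)\le2-\gamma$. So each term is $O(d^{3-\gamma})$. □

## C Tools Used in the Analysis

**Lemma 13** (Gaussian isoperimetry; Ledoux, 2001). *If a closed subset of a Euclidean space has standard Gaussian measure at least $1/2$, then its $r$-neighborhood has measure at least $1-e^{-r^2/2}$.*

**Lemma 14** (Davidson and Szarek, 2001). *For $K\le m$, all singular values of a $K\times m$ standard Gaussian matrix lie in $[\sqrt m-2\sqrt K,\sqrt m+2\sqrt K]$ with probability at least $1-2e^{-K/2}$.*

**Lemma 15** (Matrix multiplication). *Let $\gamma_0$ be the supremum of the $\gamma$ for which a $d\times d$ by $d\times\lceil d^\gamma\rceil$ product takes $d^{2+o(1)}$ operations.*

1. *We have $\omega\le2.371552$ and $\gamma_0\ge0.321334$ (Vassilevska Williams et al., 2024). So Condition 1 holds with $\gamma=0.314$.*
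2. *We have $\omega\le9/4$ (OpenAI, 2026) and $\gamma_0\ge1/2$ (Uznański, 2026); see also Amanov et al. (2026). So Condition 1 holds with $\gamma=1/3$.*

The sources for part 2 are preprints. Using only part 1, all our results hold with $2.686$ in place of $8/3$ and $1.686$ in place of $5/3$.

## References

- Z. Allen-Zhu and L. Orecchia (2017). Linear coupling: an ultimate unification of gradient and mirror descent. *ITCS*.
- A. Amanov, M. van den Berg and J. Zuiddam (2026). Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054.
- D. Atkinson and P. Vaidya (1995). A cutting plane algorithm for convex programming that uses analytic centers. *Math. Programming*.
- G. Braun, C. Guzmán and S. Pokutta (2017). Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. *IEEE Trans. Inf. Theory*.
- S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford (2019). Complexity of highly parallel non-smooth convex optimization. *NeurIPS*.
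- M. Cohen, Y. T. Lee and Z. Song (2019). Solving linear programs in the current matrix multiplication time. *STOC*.
- K. Davidson and S. Szarek (2001). Local operator theory, random matrices and Banach spaces. *Handbook of the Geometry of Banach Spaces*.
- J. Duchi, P. Bartlett and M. Wainwright (2012). Randomized smoothing for stochastic optimization. *SIAM J. Optim.*
- G. Evensen (1994). Sequential data assimilation with a nonlinear quasi-geostrophic model using Monte Carlo methods to forecast error statistics. *J. Geophys. Res.*
- H. Jiang, Y. T. Lee, Z. Song and S. C. Wong (2020). An improved cutting plane method for convex optimization, convex-concave games and its applications. *STOC*.
- M. Ledoux (2001). *The Concentration of Measure Phenomenon*. AMS.
- Y. T. Lee, A. Sidford and S. C. Wong (2015). A faster cutting plane method and its implications for combinatorial and convex optimization. *FOCS*.
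- Y. T. Lee, Z. Song and Q. Zhang (2019). Solving empirical risk minimization in the current matrix multiplication time. *COLT*.
- L. Lovász (1983). Submodular functions and convexity. *Mathematical Programming: The State of the Art*.
- A. Nemirovski and D. Yudin (1983). *Problem Complexity and Method Efficiency in Optimization*. Wiley.
- OpenAI (2026). An upper bound of 9/4 for the matrix multiplication exponent. Preprint.
- M. Pilanci and M. Wainwright (2017). Newton sketch. *SIAM J. Optim.*
- P. Uznański (2026). Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
- P. Vaidya (1989). A new algorithm for minimizing convex functions over convex sets. *FOCS*.
- V. Vassilevska Williams, Y. Xu, Z. Xu and R. Zhou (2024). New bounds for matrix multiplication: from alpha to omega. *SODA*.
- J. Wang and T. Zhang (2017). Improved optimization of finite sums with minibatch stochastic variance reduced proximal iterations. arXiv preprint.
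- B. Woodworth and N. Srebro (2016). Tight complexity bounds for optimizing composite objectives. *NeurIPS*.
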